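\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\begin{document}

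\title{The Hasse principle for Kummer varieties of odd prime order,\\
and points defined by a single radical}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Section 2 establishes a Hasse principle for the varieties
\[
X=\{(x_1,\dots,x_p)\in T^p:\ x_1+\dots+x_p=0\}/\Gamma ,
\]
where $p$ is an odd prime, $T$ is a $p$-covering of an abelian variety $A$ with large Galois image modulo $p$, and $\Gamma$ is $\mu_p$ or another suitable form of $\Z/p\Z$. We assume that Tate--Shafarevich groups are finite and that a sign, given by local constants, equals $-1$. For $p=3$ these varieties include the K3 surfaces branched along the dual of a plane cubic. As an application, we give conditions under which a genus one curve of degree $p$ over $\Q$ has a point over a field $\Q(\sqrt[p]{a})$. The points come from the parity of Selmer ranks in dihedral extensions. The new step is a twisting procedure which moves Selmer classes from one eigenspace to the next until they cancel in pairs.
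\end{abstract}

\section{The Tate--Shafarevich conjecture and the Hasse principle}

Throughout, $k$ is a number field with completions $k_v$, and $A$ is a non-zero principally polarised abelian variety over $k$. We write $G_K$ for the absolute Galois group of a field $K$.

Two definitions will be needed.

\begin{definition}[$p$-covering]
A $p$-covering of $A$ is a torsor $T$ under $A$ together with a morphism $\pi:T\to A$ such that $\pi(x+P)=\pi(x)+pP$. It is determined by the class $c\in H^1(k,A[p])$ of the torsor $\pi^{-1}(0)$.

A genus one normal curve $C\subset\mathbb{P}^{p-1}$ ($p\ge3$) with hyperplane class $H$ is a $p$-covering of its Jacobian, through $\pi(x)=p[x]-H$.
\end{definition}

\begin{definition}[Selmer rank]
For a number field $K\supset k$, let $X_p(A/K)$ be the Pontryagin dual of $\Sel_{p^\infty}(A/K)$, tensored with $\Q_p$. Its dimension is denoted by $\rk_p(A/K)$.
\end{definition}

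The Selmer rank equals the Mordell--Weil rank if the following holds.

\begin{conjecture}[Tate--Shafarevich]\label{TS}
For every number field $K\supset k$, the group $\Sha(A/K)[p^\infty]$ is finite.
\end{conjecture}

For elliptic curves over $K=\Q$ of Selmer rank at most one, a proof has been announced in \cite{OAI}; see \cite{CTS} for consequences concerning the Hasse principle. That case does not cover the extensions used below, and we keep the conjecture as a hypothesis.

The parity of Selmer ranks is much better understood. For an elliptic curve over $\Q$ it is given by the root number (T.~and V.~Dokchitser \cite{DD}). Its variation in a dihedral extension is a sum of local constants (Mazur and Rubin \cite{MR}), and it agrees with the variation of root numbers (de La Rochefoucauld \cite{dLR}, for $p\geq5$). With Conjecture \ref{TS}, such results produce points. They do not say which torsors these points split, and this is what the next two questions require.

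\begin{question}\label{Q1}
Let $X$ be the quotient of a torsor under an abelian variety by a finite group scheme. When does the smooth locus of $X$ satisfy the Hasse principle?
\end{question}

\begin{question}\label{Q2}
Does a genus one curve over $k$ have a point expressible by radicals? If so, how many radicals are needed?
\end{question}

Partial answers are available:
\begin{itemize}
\item Question \ref{Q1} was studied for diagonal cubic surfaces by Swinnerton-Dyer \cite{SD}. It was studied for Kummer varieties, where the group has order $2$, by Skorobogatov and Swinnerton-Dyer \cite{SSD}, Harpaz and Skorobogatov \cite{HS} and Morgan \cite{Mo}. These papers assume the finiteness of Tate--Shafarevich groups and impose Galois or local conditions.
\item For Question \ref{Q2}, \c{C}iperiani and Wiles \cite{CW} showed that a genus one curve over $\Q$ has a solvable point if its Jacobian is semistable and it has points over all the fields $\Q_\ell$.
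\end{itemize}

The rest of the paper treats Question \ref{Q1} for groups of odd prime order. For the group $\mu_p$, the answer shows that one radical often suffices in Question \ref{Q2}.

\section{The Hasse principle for Kummer varieties of order $p$}

\subsection{Statement of the main theorem and applications to curves of genus one}

Let $p$ be an odd prime and $\omega:G_k\to\F_p^\times$ the cyclotomic character. Let $\theta:G_k\to\F_p^\times$ be a character of order $d$. Denote by $M$ the field cut out by $\theta$, and put $\Delta=\Gal(M/k)$ and $\Gamma=\F_p(\theta)$. We view $\Gamma$ as a group scheme over $k$, and we assume:
\begin{itemize}
\item[(H1)] the image of $G_k$ in $\mathrm{GSp}(A[p])$ contains $\Sp(A[p])$;
\item[(H2)] $d$ is even, and there is $\sigma_0\in G_k$ such that $\eta:=\theta(\sigma_0)=\omega(\sigma_0)$ has order $d$.
\end{itemize}
There are two main examples of (H2).
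\begin{itemize}
\item \emph{The radical case}: $\Gamma=\mu_p$, and $[k(\mu_p):k]$ is even.
\item \emph{The dihedral case}: $M/k$ is quadratic, and some real place of $k$ becomes complex in $M$. If $p=3$ and $\mu_3\not\subset k$, every quadratic extension is allowed.
\end{itemize}

Fix a $p$-covering $(T,\pi)$ of $A$, with class $c$. The sum of $p$ points of $T$ is the point of $A$ defined by
\[
x_1+\dots+x_p:=\pi(x)+\sum_i(x_i-x).
\]
It does not depend on the auxiliary point $x\in T$.

For a field $K\supset k$ and $a\in H^1(K,\Gamma)$, let $Z_a=\operatorname{Spec}F_a$ be the corresponding $\Gamma$-torsor. In the radical case $a\in K^\times/K^{\times p}$ and $F_a=K[t]/(t^p-a)$. A geometric point of $\Res_{F_a/K}T$ is a family of $p$ points of $T$ indexed by $Z_a$. Let
\[
Y_a\subset\Res_{F_a/K}T
\]
be the variety of families with sum zero. A $K$-point of $Y_a$ is in particular an $F_a$-point of $T$.

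The group $\Gamma$ acts on $Y_a$ through $Z_a$, freely outside the finite set of constant families. The varieties $Y_a$ are the twists of $Y_0$ by $\Gamma$-torsors. We call
\[
X=Y_0/\Gamma
\]
the \emph{Kummer variety of order $p$} attached to $T$ and $\Gamma$, and we denote by $X^\circ$ the image of the free locus, which is the smooth locus. The variety $X$ has dimension $(p-1)\dim A$ and trivial canonical class. For $p=2$ the same construction gives the usual Kummer variety of a $2$-covering.

\begin{definition}
A family $(a_v)_v\in\prod_vH^1(k_v,\Gamma)$ is \emph{admissible} if $Y_{a_v}(k_v)\neq\emptyset$ for all $v$. Put $M_v=M\otimes_kk_v$, let $N$ denote the norm, and set
\[
\delta_v(a_v)=\dim_{\F_p}A(M_v)/N A(M_v\otimes_{k_v}F_{a_v}).
\]
Let $\Sigma_0$ be the set of places which divide $p$ or at which $A$ has bad reduction. The \emph{sign} of the family is
\[
(-1)^{\rk_p(A/M)+\sum_{v\in\Sigma_0}\delta_v(a_v)} .
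\]
\end{definition}

Every point of $X^\circ(k_v)$ lifts to some $Y_{a_v}$. Conversely, $Y_{a_v}(k_v)$ is Zariski dense as soon as it is non-empty. Admissible families therefore exist exactly when $X^\circ$ has points everywhere locally.

\begin{theorem}\label{main}
Assume (H1) and (H2), and that $\Sha(A/L)[p^\infty]$ is finite for all cyclic extensions $L/M$ of degree $p$. Let $(a_v)$ be an admissible family of sign $-1$, and $\Sigma$ a finite set of places of $k$. Then there are infinitely many $a\in H^1(k,\Gamma)$ such that:
\begin{itemize}
\item $a$ restricts to $a_v$ for all $v\in\Sigma$;
\item $F_a$ is a field, totally ramified over $k$ at some place outside $\Sigma\cup\Sigma_0$;
\item $Y_a(k)$ is Zariski dense in $Y_a$.
\end{itemize}
In particular $T(F_a)\neq\emptyset$, and $X^\circ(k)$ is Zariski dense in $X$.
\end{theorem}

\begin{remark}
The proof draws on the following earlier ideas.
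\begin{itemize}
\item The plan of twisting until a Selmer group is small, and then using the Cassels--Tate pairing, is that of \cite{SD,SSD,HS}. Splitting a torsor in a ramified solvable extension where new points appear is the idea of \cite{CW}.
\item The twisted abelian varieties, the constants $\delta_v$ and the pairing in Proposition \ref{reduction} come from \cite{MR}. Lowering a Selmer rank by ramifying at one place at a time is a technique of \cite{MR2}. For $d=2$, the auxiliary places below play the role of Kolyvagin's primes.
\item Let $A=E$ be an elliptic curve, $d=2$ and $p\ge5$. Let $a\ne0$ be a global class, $L=MF_a$, and $\tau$ an irreducible representation of degree $2$ of $\Gal(L/k)=D_{2p}$. By \cite{MR} and \cite[Theorem 2.1]{dLR},
\[
(-1)^{\sum_v\delta_v(a)}=(-1)^{\langle 1\oplus\theta\oplus\tau,X_p(E/L)\rangle}=W(E/k,1\oplus\theta\oplus\tau).
\]
So the sign is the root number $W(E/k,\tau)$ whenever the $p$-parity conjecture holds for $E/M$. We shall not use this.
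\end{itemize}
For $d>2$ the relevant Selmer group has $d$ eigenspaces, most of which are not self-dual. What is added here is a way of emptying them while keeping the class $c$ (section \ref{moves}).
\end{remark}

In the four corollaries below we assume Conjecture \ref{TS}. They are deduced from the theorem in the appendix.

\begin{corollary}\label{hasse}
Assume (H1), (H2) and one of the following conditions.
\begin{enumerate}
\item[(i)] The rank $\rk_p(A/M)$ is odd, and each $v\in\Sigma_0$ has an even number of places of $M$ above it.
\item[(ii)] $A$ is an elliptic curve with split multiplicative reduction at a place $w\nmid p$ such that $T(k_w)\neq\emptyset$, $\theta=\omega$ on $G_{k_w}$, and the number of places of $M$ above $w$ is odd.
\end{enumerate}
If $X^\circ(k_v)\ne\emptyset$ for all $v$, then $X^\circ(k)$ is Zariski dense in $X$.
\end{corollary}

For a ternary cubic form $f$, let $f^*(u_0,u_1,u_2)$ be the discriminant of the restriction of $f$ to the line with coordinates $u$. This sextic form defines the dual curve. If $f$ is smooth, the surface $z^2=Df^*(u)$ is a K3 surface with nine singular points.

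\begin{corollary}\label{K3}
Let $f=0$ be a smooth plane cubic over $\Q$ whose Jacobian $E$ has conductor $N_E$ and surjective representation modulo $3$. Let $D\in\Q^\times$ be a non-square. Assume one of the following conditions.
\begin{enumerate}
\item[(i)] $D<0$, and all primes dividing $3N_E$ split in $\Q(\sqrt D)$.
\item[(ii)] $E$ has split multiplicative reduction at a prime $\ell\equiv2\pmod 3$ which is inert in $\Q(\sqrt D)$, and the cubic has a $\Q_\ell$-point.
\end{enumerate}
If the surface $z^2=Df^*(u)$ has smooth points over every completion of $\Q$, then its rational points are Zariski dense.
\end{corollary}

\begin{corollary}\label{radical}
Let $C\subset\mathbb{P}^{p-1}$ be a genus one normal curve over $\Q$ whose Jacobian $E$ has surjective representation modulo $p$. Suppose that $C(\Q_\ell)\neq\emptyset$ for all $\ell\mid pN_E$, and assume one of the following conditions.
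\begin{enumerate}
\item[(i)] $\left(\frac{-N_E}{p}\right)=-1$.
\item[(ii)] $E$ has split multiplicative reduction at a prime $\ell$ with $\left(\frac{\ell}{p}\right)=-1$.
\end{enumerate}
Then $C$ has a point over $\Q(\sqrt[p]{a})$ for infinitely many $a\in\Q^\times/\Q^{\times p}$.
\end{corollary}

\begin{corollary}\label{sha}
Let $E/\Q$ be an elliptic curve, and let $C$ represent an element of odd order $n$ of $\Sha(E/\Q)$. Suppose that, for each $p\mid n$, the representation modulo $p$ is surjective and condition (ii) of Corollary \ref{radical} holds. Then $C$ has a point over a field of degree $n$ obtained from $\Q$ by a tower of radical extensions. If $n$ is squarefree, this field can be taken of the form $\Q(\sqrt[n]{a})$.
\end{corollary}

The degree $n$ is the least possible, since the order of $C$ divides the degree of each of its points.

\subsection{Reduction to the case of a Selmer group of dimension one}

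For $K\supset k$ and $a\in H^1(K,\Gamma)$, put
\[
R_a=\Res_{F_a/K}A,\qquad B_a=\ker(N:R_a\to A).
\]
Over $\overline K$ we have $R_a\simeq A^p$ and $B_a\simeq A^{p-1}$. The product polarisation of $R_a$ is principal, and it identifies the dual $B_a^\vee$ with $R_a/A$, where $A$ is embedded diagonally. Its restriction to $B_a$ is the natural map
\[
\iota:B_a\longrightarrow B_a^\vee=R_a/A,\qquad\ker\iota=A[p].
\]
Let
\[
\cL_a(K)=\ker\bigl(H^1(K,A[p])\to H^1(K,B_a)\bigr)
\]
be the Kummer image attached to $\iota$. The variety $Y_a$ is a torsor under $B_a$, and its constant families form the $A[p]$-torsor $\pi^{-1}(0)$. Hence
\begin{equation}\label{points}
Y_a(K)\neq\emptyset\iff c\in\cL_a(K).
\end{equation}
By corestriction, this condition can be tested over any finite extension of $K$ of degree prime to $p$.

For a global class $a\in H^1(k,\Gamma)$, define the Selmer group
\[
S(a)=\{x\in H^1(M,A[p]):\ x_u\in\cL_a(M_u)\text{ for all places $u$ of }M\}.
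\]
It is a finite $\F_p[\Delta]$-module. Since $p\nmid d$, we may regard $c$ as a $\Delta$-invariant element of $H^1(M,A[p])$.

\begin{proposition}\label{reduction}
Let $a\in H^1(k,\Gamma)$ be ramified at a finite place outside $\Sigma_0$, and put $L=MF_a$. Suppose that $c\in S(a)$, that $\dim S(a)=1$, and that $\Sha(A/L)[p^\infty]$ is finite. Then $Y_a(k)$ is Zariski dense in $Y_a$.
\end{proposition}

\begin{proof}
Write $B=B_a$. A generator $\zeta$ of $\Gamma(M)$ acts on $R_a$, $B$ and $B^\vee$ over $M$, and makes $B_M$ a module over $\Z[\zeta_p]$. The kernel of $1-\zeta$ on $B$ is $A[p]$, so there is an exact sequence
\begin{equation}\label{descent}
0\to B(M)/(1-\zeta)\to S(a)\to\Sha(B/M)[1-\zeta]\to0 .
\end{equation}
Put $W=\Sha(B/M)[p^\infty]$. This group is finite, because $B_M\times A_M$ is isogenous to $\Res_{L/M}A$. We first show that $W=0$.

The Cassels--Tate pairing
\[
\langle\ ,\ \rangle_B:W\times\Sha(B^\vee/M)[p^\infty]\to\Q_p/\Z_p
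\]
is perfect, functorial and $\Delta$-invariant. It satisfies $\langle x,y\rangle_B=-\langle y,x\rangle_{B^\vee}$; see \cite{Fl}, or apply the antisymmetry proved in \cite{PS} to the Poincar\'e class on $B\times B^\vee$.

The endomorphism $\zeta-\zeta^{-1}$ of $R_a$ induces an isomorphism $B^\vee\to B$ over $M$. Let $\phi:B\to B^\vee$ be its inverse, and let $\rho\in\Delta$ be the involution with $\theta(\rho)=-1$. The dual of $\zeta$ and the conjugate of $\zeta$ by $\rho$ are both equal to $\zeta^{-1}$. So $\phi^\vee=-\phi$ and $\rho\phi=-\phi\rho$. The perfect pairing $[x,y]=\langle x,\phi y\rangle_B$ on $W$ therefore satisfies
\[
[x,y]=[y,x],\qquad[\zeta x,y]=[x,\zeta^{-1}y],\qquad[\rho x,\rho y]=-[x,y].
\]
It follows that $\{x,y\}=[x,\rho y]$ is perfect and antisymmetric, and that $\{\alpha x,y\}=\{x,\alpha y\}$ for $\alpha\in\Z_p[\zeta_p]$.

By \eqref{descent} we have $\dim W[1-\zeta]\le1$, so $W$ is generated over $\Z_p[\zeta_p]$ by one element $x$. For all $\alpha,\beta$ we get
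\[
\{\alpha x,\beta x\}=\{\beta x,\alpha x\}=-\{\alpha x,\beta x\}.
\]
As $p$ is odd, the pairing is zero. Hence $W=0$.

The image of $c$ in $H^1(M,B)$ lies in $W$, so it vanishes. By \eqref{points} we get $Y_a(k)\neq\emptyset$, that is, $Y_a\simeq B$. It remains to prove that $B(k)$ is dense.

By \eqref{descent}, $B(M)/(1-\zeta)\neq0$. By (H1), $B(M)[1-\zeta]=A(M)[p]=0$. So $B(M)\otimes\Q$ is a non-zero vector space over $\Q(\zeta_p)$. The group $\Delta$ acts on it semilinearly, through the injective character $\theta$. By Hilbert's Theorem 90 there are non-zero invariants, so $B(k)$ is infinite.

The cyclic extension $L/M$ has degree $p$ and is ramified at a place outside $\Sigma_0$. It is thus linearly disjoint from $M(A[p])$. The image of $G_M$ still contains $\Sp(A[p])$, because this group has no non-trivial abelian quotient of order prime to $p$. So $A[p]$ is absolutely irreducible over $L$, and $\End_L(A)=\Z$. Hence $\End_M(B)\otimes\Q$ is the commutant of $\Gal(L/M)$ in its irreducible rational representation of degree $p-1$, which is the field $\Q(\zeta_p)$. Thus $B$ is simple, and its infinite subgroup $B(k)$ is Zariski dense.
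\end{proof}

\subsection{Construction of a twist with Selmer group of dimension one}

By Proposition \ref{reduction}, Theorem \ref{main} follows from the next statement, which does not use Conjecture \ref{TS}.

\begin{theorem}\label{twist}
Assume (H1) and (H2). Let $(a_v)$ be an admissible family of sign $-1$, and $\Sigma$ a finite set of places. There are infinitely many $a\in H^1(k,\Gamma)$, each ramified at some finite place outside $\Sigma\cup\Sigma_0$ and restricting to $a_v$ for $v\in\Sigma$, such that $c\in S(a)$ and $\dim S(a)=1$.
\end{theorem}

The proof has four parts:
\begin{center}
\begin{tabular}{ll}
$\bullet$ the local conditions & section \ref{local}\\
$\bullet$ the choice of auxiliary places & section \ref{aux}\\
$\bullet$ a first twist, with Selmer group of odd dimension & section \ref{first}\\
$\bullet$ the reduction of this dimension to one & section \ref{moves}
\end{tabular}
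\end{center}

We fix some notation:
\begin{itemize}
\item $v$ is a place of $k$, and $u$ is a place of $M$ above it;
\item $H^1_{\rm ur}$ is the subgroup of unramified classes;
\item $\kappa:A(K)\to H^1(K,A[p])$ is the Kummer map;
\item $\Gamma^*=\Hom(\Gamma,\mu_p)=\F_p(\omega\theta^{-1})$;
\item for an $\F_p[\Delta]$-module $S$ and $j\in\Z/d\Z$, $S_j$ is the $\theta^j$-eigenspace, so that $S=\bigoplus_jS_j$.
\end{itemize}
Poitou--Tate duality will be used in the form of \cite[Theorem 2.3.4]{MRK}.

\subsubsection{The local conditions}\label{local}

Over a local field $K$, the Weil pairing induces a perfect symmetric pairing on $H^1(K,A[p])$. A subspace equal to its orthogonal complement is called \emph{Lagrangian}.

\begin{lemma}\label{loc}
Let $K$ be a finite extension of $k_v$, with $v$ finite, and let $a\in H^1(K,\Gamma)$.
\begin{enumerate}
\item $\cL_a(K)$ is Lagrangian.
\item $\cL_0(K)=\kappa(A(K))$, and $\cL_0(K)\cap\cL_a(K)=\kappa(NA(F_a))$.
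\item If $v\notin\Sigma_0$ and $F_a/K$ is unramified, then $\cL_a(K)=H^1_{\rm ur}(K,A[p])$.
\item If $v\notin\Sigma_0$ and $F_a/K$ is a totally ramified field extension, then $\cL_a(K)\cap H^1_{\rm ur}(K,A[p])=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Being a polarisation, $\iota$ is its own dual. By Tate local duality, $\cL_a(K)$ is Lagrangian for the pairing which $\iota$ defines on its kernel $A[p]$. Over $\overline K$, the pair $(B_a,\iota)$ is isomorphic to $(B_0,\iota)$ by a map which is the identity on $A[p]$. So this pairing does not depend on $a$. Taking $a=0$ shows that it is $G_k$-equivariant. By (H1) and Schur's lemma it is a non-zero multiple of the Weil pairing.

2. The $p$-covering with class $\kappa(Q)$ is $A$ with the map $\pi(x)=px-Q$. A family $(x_i)$ has sum zero for this covering exactly when the usual sum of the $x_i$ is $Q$. By \eqref{points}, $\kappa(Q)\in\cL_a(K)$ if and only if $Q\in NA(F_a)$.

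The algebra $F_0$ has $K$ as a factor. So for $a=0$ the norm is surjective, and any covering with an $F_0$-point has a $K$-point. Both assertions follow.

3. Here $B_a$ has good reduction, and the degree of $\iota$ is prime to the residue characteristic. The Kummer image is then the unramified subgroup.

4. The kernel of reduction in $A(K)$ is $p$-divisible, and the norm induces multiplication by $p$ on the special fibre. So $NA(F_a)=pA(K)$. Now apply 2, noting that $\kappa(A(K))=H^1_{\rm ur}(K,A[p])$.
\end{proof}

In particular,
\begin{equation}\label{delta}
\delta_v(a)=\sum_{u\mid v}\dim\cL_0(M_u)/\bigl(\cL_0(M_u)\cap\cL_a(M_u)\bigr).
\end{equation}
The terms of this sum are all equal, since $\Delta$ permutes the places $u$ transitively.

\begin{lemma}\label{even}
If $v\notin\Sigma_0$ is finite and $a\in H^1(k_v,\Gamma)$, then $\delta_v(a)$ is even.
\end{lemma}

\begin{proof}
If $a$ is unramified over $M_u$, then $\delta_v(a)=0$ by Lemma \ref{loc}.

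Otherwise, $a$ induces a non-zero $G_{k_v}$-equivariant homomorphism from the tame inertia group of $M_u$ to $\Gamma$. This forces $\theta=\omega$ on $G_{k_v}$. Let $q\in\F_p^\times$ be the norm of $v$, let $e$ be the order of $q$, and let $\sigma$ be the Frobenius acting on $A[p]$. There are $d/e$ places above $v$, so Lemma \ref{loc} gives
\[
\delta_v(a)=\frac de\dim A(M_u)[p]=\frac de\sum_{\alpha\in\langle q\rangle}\dim\ker(\sigma-\alpha).
\]
If $e$ is odd, then $d/e$ is even. If $e$ is even, the involution $\alpha\mapsto q/\alpha$ of $\langle q\rangle$ has no fixed point. By the Weil pairing it preserves $\dim\ker(\sigma-\alpha)$, so the sum is even.
\end{proof}

\subsubsection{The auxiliary places}\label{aux}

Put $M'=M(A[p])$. This field contains $\mu_p$. The group $\Sp(A[p])$ has no non-trivial abelian quotient of order prime to $p$, so (H1) gives
\[
\Gal(M'/M(\mu_p))=\Sp(A[p]).
\]

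Let $m\in\Z/d\Z$. Since $d$ is even, $m\ne1-m$. Write $A[p]$ as an orthogonal sum of planes, and define a symplectic similitude of multiplier $\eta$ as follows.
\begin{itemize}
\item On the first plane it has eigenvalues $\eta^m$ and $\eta^{1-m}$.
\item On each other plane it is multiplication by an element of $\F_{p^2}\setminus\F_p$ of norm $\eta$.
\end{itemize}
After multiplying $\sigma_0$ by an element of $G_{M(\mu_p)}$, we obtain $\sigma_{(m)}\in G_k$ which acts by this similitude and satisfies $\theta(\sigma_{(m)})=\omega(\sigma_{(m)})=\eta$.

\begin{definition}
A finite place $v\notin\Sigma_0$ has \emph{type $m$} if it is unramified in $M'$ and its Frobenius is conjugate to $\sigma_{(m)}$ in $\Gal(M'/k)$.
\end{definition}

Such a place is inert in $M$. Over $k_v$ we have $\Gamma\simeq\mu_p$ and $\Gamma^*\simeq\F_p$. Put $U=H^1_{\rm ur}(M_u,A[p])$. Then
\[
U_j=H^1_{\rm ur}(k_v,A[p]\otimes\theta^{-j})\simeq A[p]/(\sigma_{(m)}-\eta^j),
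\]
and therefore
\begin{equation}\label{U}
U=U_m\oplus U_{1-m},\qquad\dim U_m=\dim U_{1-m}=1 .
\end{equation}

\begin{lemma}\label{cheb}
Let $S\subset H^1(M,A[p])$ be a finite $\Delta$-stable subspace, and $H\subset H^1(k,\Gamma^*)$ a finite subspace. Choose a subspace of codimension at most one in each of $S_m$, $S_{1-m}$ and $H$. There are infinitely many places $v$ of type $m$ at which these three subspaces are the kernels of localisation.
\end{lemma}

\begin{proof}
We first check that $S$ and $H$ restrict injectively to $G_{M'}$.

The central element $-1$ of $\Gal(M'/M)$ gives $H^1(M'/M,A[p])=0$. The subgroup $\Sp(A[p])$ of $\Gal(M'/k)$ has index prime to $p$, so
\[
H^1(M'/k,\Gamma^*)=\Hom_{G_k}(\Sp(A[p])^{\rm ab},\Gamma^*).
\]
The symplectic group is perfect unless it is $\mathrm{SL}_2(\F_3)$. In that case its abelianisation is $\F_3(\omega)$, which is not isomorphic to $\Gamma^*$ because $\theta\neq1$. So this group vanishes too.

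Next, the evaluation map
\[
G_{M'}\longrightarrow\Hom(S,A[p])\times\Hom(H,\Gamma^*)
\]
is surjective. Indeed, $A[p]$ is absolutely irreducible over $M$, so a proper $G_M$-submodule of the first factor would kill a non-zero element of $S$. Likewise, a proper subspace of the second factor would kill a non-zero element of $H$. Both projections are thus surjective. The two factors have no common Jordan--H\"older constituent under $\Sp(A[p])$, and the claim follows.

Identify $S_j$ with a subspace of $H^1(k,A[p]\otimes\theta^{-j})$. Let $\gamma\in G_{M'}$. Consider a place at which all our classes are unramified, and whose Frobenius is $\gamma\sigma_{(m)}$ in the finite Galois extension which they cut out over $M'$. The localisation of a cocycle $x$ at this place is the image of
\[
x(\gamma\sigma_{(m)})=x(\gamma)+x(\sigma_{(m)})
\]
in the coinvariants of Frobenius. For $S_m$, $S_{1-m}$ and $H$ these coinvariants are lines. By the surjectivity above, we can choose $\gamma$ so that the three localisation maps are any given linear forms. Chebotarev's theorem concludes the proof.
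\end{proof}

\subsubsection{A first twist}\label{first}

Enlarge $\Sigma$ so that it contains $\Sigma_0$, the infinite places, and the places where $\theta$ or $c$ is ramified. By Lemma \ref{cheb} there is a place $v_0\notin\Sigma$ of type $0$ with $c_{v_0}=0$. Replace $a_{v_0}$ by a ramified class, and add $v_0$ to $\Sigma$. The family remains admissible, with the same sign. There are infinitely many choices for $v_0$, so it is enough to construct one class $a$ for each choice.

For a finite set $\Sigma'\supset\Sigma$, let $H(\Sigma')\subset H^1(k,\Gamma^*)$ be the finite group of classes unramified outside $\Sigma'$. By repeated use of Lemma \ref{cheb}, choose a finite set $R$ of places of type $0$, disjoint from $\Sigma$, such that:
\begin{itemize}
\item $c_v=0$ for all $v\in R$;
\item no non-zero element of $H(\Sigma)$ is trivial at all $v\in R$.
\end{itemize}
By Poitou--Tate duality, the second condition implies that the classes of $H^1(k,\Gamma)$ unramified outside $\Sigma\cup R$ map onto $\bigoplus_{v\in\Sigma}H^1(k_v,\Gamma)$. Let $a$ be such a class which restricts to $a_v$ for all $v\in\Sigma$.

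We have $c\in S(a)$. The local condition holds on $\Sigma$ by admissibility, on $R$ because $c_v=0$, and elsewhere by part 3 of Lemma \ref{loc}.

We also claim that $\dim S(a)$ is odd. By \cite[Theorem 1.4]{MR}, if two Selmer groups in $H^1(M,A[p])$ are defined by Lagrangian conditions $\cL_u$ and $\cL'_u$, their dimensions differ by $\sum_u\dim\cL_u/(\cL_u\cap\cL'_u)$ modulo $2$. Since $S(0)=\Sel_p(A/M)$, formula \eqref{delta} and Lemma \ref{even} give
\[
\dim S(a)\equiv\dim\Sel_p(A/M)+\sum_{v\in\Sigma_0}\delta_v(a_v)\pmod2 .
\]
Moreover $\dim\Sel_p(A/M)\equiv\rk_p(A/M)\pmod 2$. This holds because $A(M)[p]=0$, and because the Cassels--Tate pairing is alternating and perfect on the quotient of $\Sha(A/M)[p^\infty]$ by its divisible part. The sign is $-1$, so the claim follows.

\subsubsection{Moving and cancelling eigenspaces}\label{moves}

Call a class $a\in H^1(k,\Gamma)$ \emph{suitable} if it restricts to $a_v$ for $v\in\Sigma$, if $c\in S(a)$, and if $\dim S(a)$ is odd. We have just constructed one. The \emph{spectrum} of a suitable class is the multiset of elements $j\in\Z/d\Z$ for which $\theta^j$ occurs in $S(a)/\F_pc$, counted with multiplicity.

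\begin{proposition}\label{move}
Let $a$ be suitable, and let $m$ belong to its spectrum.
\begin{enumerate}
\item If $1-m$ also belongs to the spectrum, there is a suitable class whose spectrum is obtained by deleting one copy of $m$ and one copy of $1-m$.
\item There is a suitable class whose spectrum is obtained by replacing one copy of $m$ by $m-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $S=S(a)$, and let $\Sigma'$ be the union of $\Sigma$ and the places where $a$ ramifies. By Lemma \ref{cheb} there is a place $v\notin\Sigma'$ of type $m$ at which localisation is:
\begin{itemize}
\item zero on $H(\Sigma')$ and on $c$;
\item non-zero on $S_m$;
\item non-zero on $S_{1-m}$ in case 1, and zero on $S_{1-m}$ in case 2.
\end{itemize}
These conditions are compatible, since the spectrum is that of $S/\F_pc$.

As $H(\Sigma')$ vanishes at $v$, Poitou--Tate duality gives a class $b\in H^1(k,\Gamma)$ which is trivial on $\Sigma'$, ramified at $v$ and unramified elsewhere. Put $a'=a+b$. The local conditions for $a$ and $a'$ agree on $\Sigma'$. By Lemma \ref{loc} they also agree outside $\Sigma'\cup\{v\}$. At the place $u$ above $v$ they are
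\[
U=H^1_{\rm ur}(M_u,A[p])\qquad\text{and}\qquad U'=\cL_{a'}(M_u).
\]
By Lemma \ref{loc} and \eqref{U}, these are complementary $\Delta$-stable Lagrangian planes in $H^1(M_u,A[p])$.

Let $S^{\rm str}\subset S^{\rm rel}$ be the Selmer groups with the zero condition at $u$ and with no condition at $u$, the other conditions being unchanged. Then $c\in S^{\rm str}$. By Poitou--Tate duality, the image $V$ of $S^{\rm rel}$ in $H^1(M_u,A[p])$ is Lagrangian. We have isomorphisms of $\Delta$-modules
\[
S(a)/S^{\rm str}\simeq V\cap U,\qquad S(a')/S^{\rm str}\simeq V\cap U'.
\]

\emph{Case 1.} Here $V\cap U=U$. So $V=U$ and $V\cap U'=0$. Thus $S(a')=S^{\rm str}$, which is obtained from $S(a)$ by removing $\theta^m$ and $\theta^{1-m}$.

\emph{Case 2.} Here $V\cap U=U_m$. The quadratic space $U_m^\perp/U_m$ is a hyperbolic plane, so it has exactly two isotropic lines. The only Lagrangians containing $U_m$ are therefore
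\[
U\qquad\text{and}\qquad U_m\oplus(U'\cap U_m^\perp),
\]
and $V$ must be the second one. Hence $V\cap U'$ is the line $U'\cap U_m^\perp$. This line pairs perfectly with $U_{1-m}$, and the pairing is $\Delta$-invariant. So $\Delta$ acts on it by $\theta^{m-1}$. Thus $S(a')$ is obtained from $S(a)$ by replacing $\theta^m$ by $\theta^{m-1}$.

In both cases $c\in S(a')$ and the parity of the dimension is unchanged, so $a'$ is suitable.
\end{proof}

We can now prove Theorem \ref{twist}. Choose a suitable class $a$ with $\dim S(a)$ minimal, and suppose that $\dim S(a)\ge3$. The spectrum then has at least two entries, say $m$ and $m'$, which may be equal. Apply part 2 of Proposition \ref{move} to the first entry until it becomes $1-m'$, and then apply part 1. The dimension drops by $2$, which contradicts minimality.

Hence $\dim S(a)=1$. The class $a$ is ramified at $v_0$, where $\Gamma\simeq\mu_p$, so $F_a$ is a field totally ramified at $v_0$. Theorems \ref{twist} and \ref{main} are proved. \hfill$\blacksquare$

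\begin{remark}
The argument has two limits, besides its use of Conjecture \ref{TS}.
\begin{itemize}
\item If all admissible families have sign $+1$, it gives nothing. Parity does not force a Selmer group of dimension two to come from points.
\item It needs $d$ to be even. For $\theta=1$, $p=3$, $c=0$ and $A$ an elliptic curve, $X$ is the surface studied in \cite{FKK} in connection with rank growth in cyclic cubic fields. We prove nothing about that surface.
\end{itemize}
\end{remark}

\section{Appendix}

This appendix contains two local computations and the deduction of the corollaries. The first computation lets us change the sign.

\begin{lemma}\label{tate}
Let $A=E$ and $w$ satisfy condition (ii) of Corollary \ref{hasse}. Let $a\in H^1(k_w,\Gamma)\simeq k_w^\times/k_w^{\times p}$ be the class of a uniformiser. Then $Y_0(k_w)$ and $Y_a(k_w)$ are non-empty, $\delta_w(0)=0$, and $\delta_w(a)$ is odd.
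\end{lemma}

\begin{proof}
Since $d$ is even and the number of places above $w$ is odd, $\omega=\theta$ is non-trivial on $G_{k_w}$. So all units of $k_w$ are $p$-th powers. The uniformiser is a norm from $F_a$, hence $NF_a^\times=k_w^\times$.

Write $E=\mathbb{G}_m/q^{\Z}$ with $q\in k_w^\times$. Then $NE(F_a)=E(k_w)$. As $T(k_w)\ne\emptyset$, part 2 of Lemma \ref{loc} shows that $c_w$ lies in both $\cL_0(k_w)$ and $\cL_a(k_w)$.

For $u\mid w$, the extension $L_u=M_uF_a$ of $M_u$ is cyclic of degree $p$. The element $q$ is a norm from $F_a$ to $k_w$, hence from $L_u$ to $M_u$. So
\[
E(M_u)/NE(L_u)=M_u^\times/NL_u^\times,
\]
which has order $p$. Therefore $\delta_w(a)$ is the number of places above $w$. Finally $\delta_w(0)=0$ by \eqref{delta}.
\end{proof}

The second computation shows that, for a genus one normal curve and $\Gamma=\mu_p$, the places of good reduction prime to $p$ impose no condition.

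\begin{lemma}\label{good}
Let $\Gamma=\mu_p$, and let $T\subset\mathbb{P}^{p-1}$ be a genus one normal curve with Jacobian $E$. For every $v\notin\Sigma_0$ there is $a\in H^1(k_v,\mu_p)$ with $Y_a(k_v)\ne\emptyset$.
\end{lemma}

\begin{proof}
At an infinite place $c_v=0$, so let $v$ be finite. The period-index obstruction is a quadratic map on $H^1(k_v,E[p])$. Its associated bilinear form is, up to sign, the cup product, and it vanishes on the classes of normal curves in $\mathbb{P}^{p-1}$ (see \cite{ON}). So $c_v$ is isotropic.

Put $h=\dim E(k_v)[p]$, so that $\dim H^1(k_v,E[p])=2h$.
\begin{itemize}
\item If $h=0$, then $c_v=0$.
\item If $h=1$, there are exactly two isotropic lines. By Lemma \ref{loc} they are $\cL_0(k_v)$ and $\cL_a(k_v)$, where $a$ is a uniformiser. One of them contains $c_v$.
\item If $h=2$, then $H^1(k_v,E[p])=E[p]\otimes H^1(k_v,\F_p)$. The pairing is the tensor product of two perfect alternating forms on planes, so the isotropic vectors are the pure tensors. Thus $c_v$ is the image of some $a\in H^1(k_v,\mu_p)$ under a homomorphism $\varphi:\mu_p\to E[p]$. This gives a $\varphi$-equivariant morphism $Z_a\to\pi^{-1}(0)\subset T$. The sum of this family is $\sum_{\gamma\in\mu_p}\varphi(\gamma)=0$, so it is a point of $Y_a(k_v)$.\qedhere
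\end{itemize}
\end{proof}

\begin{proof}[Proof of Corollary \ref{hasse}]
Take any admissible family. In case (i), for $v\in\Sigma_0$, the sum \eqref{delta} has an even number of equal terms. So the sign is $-1$. In case (ii), Lemma \ref{tate} lets us choose $a_w$ so that the sign is $-1$. In both cases Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{K3}]
Take $p=3$, $M=\Q(\sqrt D)$, and let $T$ be the cubic. Then $Y_0$ parametrises line sections of $T$, with their three points indexed by $\Gamma$. So $X$ is a double cover of the dual plane. The scheme $\Gamma=\operatorname{Spec}(\Q\times M)$ has discriminant $D$, and the section of $T$ by a general line $u$ has discriminant $f^*(u)$. Hence $X$ is the surface $z^2=Df^*(u)$.

In case (i), the root number of $E/M$ is $-1$. By \cite{DD}, applied to $E$ and to its twist by $D$, the rank $\rk_3(E/M)$ is odd. So condition (i) of Corollary \ref{hasse} holds.

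In case (ii), both $\theta$ and $\omega$ restrict to the unramified quadratic character at $\ell$. So condition (ii) of Corollary \ref{hasse} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{radical}]
Take $\Gamma=\mu_p$ and $T=C$. Put $a_\ell=0$ for $\ell\mid pN_E$, and choose the other $a_v$ by Lemma \ref{good}. This family is admissible, and its sign is $(-1)^{\rk_p(E/\Q(\mu_p))}$.

The representation $X_p(E/\Q(\mu_p))$ of $\Delta$ is self-dual by \cite{DD2}. Its dimension therefore has the parity of $\rk_p(E/\Q)+\rk_p(E'/\Q)$, where $E'$ is the twist of $E$ by the quadratic character of conductor $p$. If $p\nmid N_E$, then by \cite{DD} the sign is
\[
W(E/\Q)\,W(E'/\Q)=\left(\frac{-N_E}{p}\right).
\]
This settles case (i).

In case (ii), $\ell$ is not a square modulo $p$, so it has an odd number of places above it in $\Q(\mu_p)$. Lemma \ref{tate} lets us choose $a_\ell$ so that the sign is $-1$. In both cases Theorem \ref{main} applies.
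\end{proof}

\begin{proof}[Proof of Corollary \ref{sha}]
First let $n=p^r$. We construct fields $\Q=k_0\subset k_1\subset\dots\subset k_r$, with $k_{i+1}=k_i(\sqrt[p]{a_i})$ of degree $p$ over $k_i$, such that:
\begin{itemize}
\item the representation of $G_{k_i}$ on $E[p]$ is surjective;
\item $k_i$ has a place $w_i$ with residue field $\F_\ell$;
\item $p^{r-i}[C]$ vanishes over $k_i$.
\end{itemize}

Suppose that $k_i$ is given, with $i<r$. The class $p^{r-i-1}[C]$ lies in $\Sha(E/k_i)[p]$, so it comes from an everywhere locally soluble $p$-covering $T$ over $k_i$. The zero family is admissible for $T$ and $\Gamma=\mu_p$. By Lemma \ref{tate}, we can make its sign $-1$ by changing it at $w_i$ if necessary. Theorem \ref{main} then gives $k_{i+1}=k_i(\sqrt[p]{a_i})$ with $T(k_{i+1})\ne\emptyset$.

This extension is totally ramified at a place outside $\Sigma_0$, so it is linearly disjoint from $k_i(E[p])$. At $w_i$, the class of $a_i$ is trivial or is that of a uniformiser, so there is a place of residue degree one above $w_i$. The three conditions thus hold for $k_{i+1}$.

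For general $n$, apply this to each primary component of $[C]$ and take the compositum. If $n$ is squarefree, we obtain the compositum of fields $\Q(\sqrt[p]{a_p})$ for $p\mid n$. This is $\Q(\sqrt[n]{a})$ with $a=\prod_{p\mid n}a_p^{n/p}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CW} M.~\c{C}iperiani and A.~Wiles: Solvable points on genus one curves, Duke Math. J. 142 (2008), 381--464.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov: Hasse principles from BSD for small Selmer corank, arXiv:2612.02859.

\bibitem{DD} T.~and V.~Dokchitser: On the Birch--Swinnerton-Dyer quotients modulo squares, Ann. of Math. 172 (2010), 567--596.

\bibitem{DD2} T.~and V.~Dokchitser: Self-duality of Selmer groups, Math. Proc. Cambridge Philos. Soc. 146 (2009), 257--267.

\bibitem{FKK} J.~Fearnley, H.~Kisilevsky and M.~Kuwata: Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves, J. London Math. Soc. 86 (2012), 539--557.

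\bibitem{Fl} M.~Flach: A generalisation of the Cassels--Tate pairing, J. reine angew. Math. 412 (1990), 113--127.

\bibitem{HS} Y.~Harpaz and A.~N.~Skorobogatov: Hasse principle for Kummer varieties, Algebra Number Theory 10 (2016), 813--841.

\bibitem{dLR} T.~de La Rochefoucauld: Invariance of the parity conjecture for $p$-Selmer groups of elliptic curves in a $D_{2p^n}$-extension, Bull. Soc. Math. France 139 (2011), 571--592.

\bibitem{MRK} B.~Mazur and K.~Rubin: Kolyvagin systems, Mem. Amer. Math. Soc. 168 (2004), no.~799.

\bibitem{MR} B.~Mazur and K.~Rubin: Finding large Selmer rank via an arithmetic theory of local constants, Ann. of Math. 166 (2007), 579--612.

\bibitem{MR2} B.~Mazur and K.~Rubin: Ranks of twists of elliptic curves and Hilbert's tenth problem, Invent. Math. 181 (2010), 541--575.

\bibitem{Mo} A.~Morgan: Hasse principle for Kummer varieties in the case of generic $2$-torsion, arXiv preprint, 2023.

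\bibitem{ON} C.~O'Neil: The period-index obstruction for elliptic curves, J. Number Theory 95 (2002), 329--339.

\bibitem{OAI} OpenAI: The Selmer converse for elliptic curves at every prime, preprint, 2026, github.com/openai/math.

\bibitem{PS} B.~Poonen and M.~Stoll: The Cassels--Tate pairing on polarized abelian varieties, Ann. of Math. 150 (1999), 1109--1149.

\bibitem{SSD} A.~N.~Skorobogatov and P.~Swinnerton-Dyer: $2$-descent on elliptic curves and rational points on certain Kummer surfaces, Adv. Math. 198 (2005), 448--483.

\bibitem{SD} P.~Swinnerton-Dyer: The solubility of diagonal cubic surfaces, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 891--912.
\end{thebibliography}
\end{document}
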